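\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\HH{\mathbb H}
\def\Y{\mathcal Y}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title[Constant mean curvature in Poincar\'e--Einstein manifolds]{Uniqueness of constant mean curvature hypersurfaces and foliations of Poincar\'e--Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Poincar\'e--Einstein manifolds of dimension $n+1$, $3\le n\le 24$, with conformal infinity of positive Yamabe type. Except in hyperbolic space, the leaves of every constant mean curvature foliation near infinity subconverge, after rescaling, to metrics of constant scalar curvature in the conformal infinity. If the Weyl tensor vanishes to infinite order at no point at infinity, the same holds for all closed connected embedded hypersurfaces with constant mean curvature tending to $n$, whatever their stability, topology or position. When the constant scalar curvature metrics are nondegenerate, this gives a complete classification. For generic conformal infinity the restriction $n\le24$ is not needed.
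\end{abstract}

\maketitle

\section{Introduction}

Huisken and Yau \cite{HY} discovered that an asymptotically Schwarzschild end of positive mass carries a canonical foliation by spheres of constant mean curvature. For $3$-manifolds asymptotic to Anti--de Sitter--Schwarzschild, such a foliation was built by Rigger \cite{Ri}. Neves and Tian \cite{NT1,NT2} proved that it is unique among foliations by stable spheres with comparable inner and outer radii. Their method is to show that the rescaled leaves approach a metric of constant curvature on the sphere at infinity, and then to rule out conformal drifting by means of the mass. Nerz \cite{Ne} weakened the asymptotic assumptions, and Chodosh, Eichmair, Shi and Zhu \cite{CESZ} replaced the condition on the radii by a bound on the Hawking mass.

Mazzeo and Pacard \cite{MP} extended the existence theory to every dimension and to general conformal infinity. In a Poincar\'e--Einstein manifold, each nondegenerate metric of constant scalar curvature in the conformal infinity determines a constant mean curvature foliation. When the Yamabe invariant is negative, the maximum principle gives uniqueness. When it is positive, as in the setting of Neves and Tian, there can be several such foliations, and the construction does not tell whether there are others.

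We prove that there are no others. Under a mild condition on the Weyl tensor we also show that their leaves are the only closed connected embedded hypersurfaces with constant mean curvature close to that of a horosphere. The latter is a statement of Alexandrov type. Brendle \cite{Br3} proved such a statement in a class of warped products, whereas we assume no symmetry. For comparison, Ma \cite{Ma} showed that stability cannot in general be dropped in asymptotically Schwarzschild manifolds.

We now describe the setting.

\begin{defi}\label{def}
A complete connected manifold $(M^{n+1},g)$, $n\ge3$, is \emph{Poincar\'e--Einstein} if $\Ric=-ng$, $M$ is the interior of a compact manifold with boundary $X$, and on a collar $X\times(0,\rho_*]$
$$g=\rho^{-2}(d\rho^2+h_\rho),\qquad h_\rho\sim h+\sum_{j\ge2}\sum_{l\le l_j}\rho^j(\log\rho)^l\,h_{jl}.$$
Here $h$ is a metric on $X$, the coefficients are smooth, $l_j=0$ for $j<n$, and the expansion can be differentiated term by term. We say that $M$ has \emph{positive type} if the conformal class $[h]$ contains a metric of positive scalar curvature.
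\end{defi}

By \cite{CDLS}, every $C^2$ conformally compact Einstein metric with smooth conformal infinity has this form, for any representative $h$. We take $\Scal(h)>0$.

Let $\Y$ be the set of metrics in $[h]$ with scalar curvature $n(n-1)$. A metric $\hat h\in\Y$ is \emph{nondegenerate} if $\Delta_{\hat h}+n$ is invertible. Let $W$ be the Weyl tensor of $g$. A point $x\in X$ is \emph{flat} if $|W|_g=O\big((\rho+d_h(x,\cdot))^k\big)$ for every $k$. A \emph{constant mean curvature foliation} is a smooth foliation of a neighborhood of infinity by closed connected hypersurfaces $(\Sigma_t)_{t\ge0}$ of constant mean curvature, whose enclosed domains increase and exhaust $M$. Our assumption on the dimension is
\begin{equation}\label{A}
n\le24,\quad\text{or the Weyl tensor of $h$ vanishes nowhere or identically.}
\end{equation}

\begin{thm}\label{main1}
Let $M$ be a Poincar\'e--Einstein manifold of positive type satisfying \eqref{A}. Let $\Sigma_i$ be closed connected embedded hypersurfaces with constant mean curvature $H_i$. Assume either that
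\begin{enumerate}
\item[(a)] $X$ has no flat point and $H_i\to n$, or that
\item[(b)] $M$ is not hyperbolic space and the $\Sigma_i$ are leaves of a constant mean curvature foliation which leave every compact set.
\end{enumerate}
Then $H_i=n\coth R_i$ with $R_i\to\infty$ and, after passing to a subsequence,
$$\Sigma_i=\{\rho=\varphi_i/\sinh R_i\},$$
where $\varphi_i$ converges in $C^\infty(X)$ to a positive function $\varphi$ with $\varphi^{-2}h\in\Y$.
\end{thm}

\begin{thm}\label{main2}
Let $M$ be a Poincar\'e--Einstein manifold of positive type satisfying \eqref{A}, and suppose that every metric in $\Y$ is nondegenerate. Then $\Y$ is finite, and the following hold.
\begin{enumerate}
\item[(i)] Every constant mean curvature foliation agrees near infinity with the Mazzeo--Pacard foliation of exactly one metric in $\Y$.
\item[(ii)] If $X$ has no flat point, there is $H_0>n$ such that every closed connected embedded hypersurface with constant mean curvature $H<H_0$ is a leaf of one of these foliations. There are exactly $\#\Y$ of them for each $H\in(n,H_0)$, and none for $H\le n$.
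\end{enumerate}
\end{thm}

\begin{rmk}
For $n\ge4$, the Weyl tensor of a generic $h$ vanishes nowhere, by transversality. In that case \eqref{A} holds and there is no flat point. Every conformal class near the round one is the conformal infinity of a Poincar\'e--Einstein metric \cite{GL}. Some hypothesis is needed in (a), since a hyperbolic manifold as in Definition \ref{def} contains embedded geodesic spheres of every radius.
\end{rmk}

\begin{rmk}
The number $24$ is the one in the compactness theorem of Khuri, Marques and Schoen \cite{KMS} for the Yamabe problem, and that theorem fails in all higher dimensions \cite{Br2,BM}. We use one algebraic result of \cite{KMS}, stated as Theorem \ref{kms}. We expect $24$ to be sharp in Theorem \ref{main1}, but we do not prove this. The Einstein equation is essential to our proof, so the three-dimensional theorems quoted above are not special cases of ours.
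\end{rmk}

Two special cases give uniqueness in the strict sense.

\begin{cor}
\begin{enumerate}
\item[(i)] If \eqref{A} holds and $[h]$ contains an Einstein metric of positive scalar curvature other than the round sphere, then $M$ has exactly one constant mean curvature foliation near infinity.
\item[(ii)] Consider the Riemannian Anti--de Sitter--Schwarzschild metric
$$V^{-1}ds^2+Vd\tau^2+s^2g_{S^{n-1}},\qquad V=1+s^2-2ms^{2-n},\quad m>0,$$
on $\R^2\times S^{n-1}$, $n\ge3$. Every closed connected embedded hypersurface with constant mean curvature close to $n$ is a level set of $s$.
\end{enumerate}
\end{cor}
\begin{proof}
In (i), $\Y$ consists of one nondegenerate metric, by the theorems of Obata \cite{Ob} and Lichnerowicz--Obata. In (ii), $|W|$ is a positive multiple of $s^{-n}$, so there is no flat point. The conformal infinity is the conformally flat product $S^1\times S^{n-1}$. If $V(s_0)=0$, the circle has length $4\pi s_0/(ns_0^2+n-2)<2\pi/\sqrt{n-2}$. In this range $\Y$ consists of a multiple of the product metric \cite{Sc}, which is nondegenerate. Theorem \ref{main2} applies in both cases.
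\end{proof}

\section{Outline of the proof}

Let $\Sigma$ have mean curvature $n\coth R$ with $R$ large. The whole argument starts from a point of $\Sigma$ that is farthest out, where $\rho$ attains its minimum $\underline\rho$. The quantity to control is
$$\delta=\underline\rho\,e^R.$$
Section \ref{prelim} shows that $\delta$ is bounded above and sets up a comparison with geodesic balls.

In Section \ref{integral} we prove that $\Sigma$ looks like a single horosphere wherever $\rho$ is comparable to $\underline\rho$. Stability would not be enough to identify the limit, in view of the examples of Gaia, Mazzeo and Miranda \cite{GMM}. We use a monotonicity formula instead. It yields a half-space theorem related to the one of Rodr\'iguez and Rosenberg \cite{RR} in $\HH^3$.

In Section \ref{intrinsic} we deduce a dichotomy. If $\delta$ stays away from zero, then $\Sigma$ is a graph over $X$ and Theorem \ref{main1} follows. If $\delta\to0$, the outermost part of $\Sigma$ resembles a geodesic sphere of radius $R$, with one point removed, about a center $a$ that drifts to infinity. We know nothing about the rest of $\Sigma$.

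Drifting is excluded in Sections \ref{defect} and \ref{strong}. As in \cite{NT1}, we study the Laplacian of a distance function on the hypersurface and test it against a first spherical harmonic. The function $\psi=d(a,\cdot)-R$ satisfies, to leading order,
$$\Delta_{S^n}\psi+n\psi=-D,$$
where $D\ge0$ is the defect in the Laplacian comparison theorem. The Einstein equation makes $D$ quadratic in $W$. It also makes all balls of radius $R$ barriers, and sliding them bounds $\psi$ from below on all of $\Sigma$. The unknown part of $\Sigma$ therefore contributes only a nonnegative point mass at the removed point. The defect leans toward the same point, so the two cannot balance.

Balancing a quadratic curvature term against a point mass is the core of Schoen's approach to compactness in the Yamabe problem; see \cite{KMS}. Here the barriers replace both the positive mass theorem and the analysis of isolated simple blow-up points. Geodesic spheres were used to study the conformal infinity in \cite{DJ,LQS}. Section \ref{final} handles flat points and completes the proofs.

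\section{Preliminaries}\label{prelim}

From now on $M$ is Poincar\'e--Einstein of positive type. By a theorem of Witten and Yau \cite{WY} (see also \cite{CG}), $X$ is connected and $\pi_1(X)\to\pi_1(M\cup X)$ is onto. Hence a closed connected embedded hypersurface $\Sigma$ bounds a compact domain $\Omega$. We let $\nu$ be the outer unit normal and $H=\dv_\Sigma\nu$.

Set $\rho=\rho_*$ outside the collar, so that $\log\rho$ is $1$-Lipschitz. The vertical lines of the collar are minimizing geodesics. We write $d_a$ for the distance to a point $a$.

\begin{lemm}\label{graph}
If $f+|\nabla f|$ is small, the boundary of $\{\rho\ge f(x)\}$ has mean curvature
$$H=n+\frac{\Scal(f^{-2}h)}{2(n-1)}+O\big((f+|\nabla f|)(f|\nabla^2f|+|\nabla f|^2+f^2)\big),$$
where norms and derivatives are taken with respect to $h$.
\end{lemm}
\begin{proof}
The Einstein equation gives $h_\rho=h-\rho^2P+O(\rho^3)$, where $P$ is the Schouten tensor of $h$ \cite{FG}. The mean curvature with respect to $\rho^2g$ is therefore
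$$\bar H=\Delta f+f\tr P+O\big((f^2+|\nabla f|^2)|\nabla^2f|+f^2+f|\nabla f|\big),$$
and $H=f\bar H+n(1+|df|^2_{h_f})^{-1/2}$. Now use
$$\frac{\Scal(f^{-2}h)}{2(n-1)}=f\Delta f-\frac n2|\nabla f|^2+f^2\tr P.\qedhere$$
\end{proof}

\begin{lemm}\label{upper}
If $\Sigma$ has constant mean curvature, then $H=n\coth R$ for some $R>0$, and $e^R\min_\Sigma\rho\le C$, where $C$ depends only on $M$.
\end{lemm}
\begin{proof}
For small $t$ the level set $\{\rho=t\}$ has mean curvature $H_t\ge n+ct^2$. Take a shortest geodesic from $\Sigma$ to this level set. Its length satisfies $\ell\ge\log(\min_\Sigma\rho/t)$. The second variation formula gives, for every function $\phi$,
$$H_t\,\phi(\ell)^2\le H\phi(0)^2+n\int_0^\ell(\phi'^2+\phi^2).$$
With $\phi(s)=e^s$ we see that $H>n$. With $\phi(s)=\sinh(R+s)$ we get $n+ct^2\le n\coth(R+\ell)$, so $te^{R+\ell}\le C$.
\end{proof}

For $x\in X$ and $s>0$, the \emph{chart of scale $s$ at $x$} is $(y,z)\mapsto(\exp_x(sy),sz)$, where $y\in\R^n$ and $z>0$. As $s\to0$, the metric in this chart converges to $b=z^{-2}(dz^2+|dy|^2)$, with all covariant derivatives, uniformly on each box $\mathcal B_L=\{|y|\le L,\ z\le L\}$. Recall that
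\begin{equation}\label{dist}
\cosh d_b\big((y,z),(y',z')\big)=\frac{|y-y'|^2+z^2+z'^2}{2zz'}.
\end{equation}

\begin{lemm}\label{chart}
Fix $L$. For small $s$, minimizing geodesics between points of $\mathcal B_L$ stay in $\mathcal B_{100L}$, and $d_g$ is smooth on $\mathcal B_L\times\mathcal B_L$ off the diagonal. As $s\to0$ we have $d_g-d_b\to0$ uniformly there. Where $d_g\ge1$, the Hessian of $d_g$ in either variable is bounded and $|\nabla(d_g-d_b)|_b\to0$ uniformly.
\end{lemm}
\begin{proof}
On $\mathcal B_{100L}$ the metric lies between the two hyperbolic metrics $z^{-2}(dz^2+(1\pm\tau)|dy|^2)$, where $\tau\to0$. By \eqref{dist}, their distance functions differ from $d_b$ by $O(\tau)$, and a curve that leaves $\mathcal B_{100L}$ is too long to be minimizing. Cutting off $g-b$ outside a larger box produces a Cartan--Hadamard metric of bounded curvature with the same distances on $\mathcal B_L$. This gives smoothness and the Hessian bound. The gradient estimate follows by interpolation.
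\end{proof}

Define the \emph{lower envelope} of $\Omega$ by $f(x)=\inf\{\rho:(x,\rho)\in\Omega\}$. The next lemma is our only source of global information.

\begin{lemm}\label{slide}
Let $\Sigma$ have mean curvature $n\coth R$. Let $G\subset X$ be a closed ball centered at $x$, near which $f$ is smooth and $\Omega$ lies locally above the graph of $f$. Set
$$Z=\{(x',\rho):x'\in G,\ \rho\le f(x')\},\qquad\Gamma=Z\cap\{x'\in\partial G\}.$$
If $\dist((x,\tau),\Gamma)>R$ for all $0<\tau\le\tau_1$, then the closed ball of radius $R$ about $(x,\tau_1)$ lies in the interior of $\Omega\cup Z$.
\end{lemm}
\begin{proof}
The boundary of $\Omega\cup Z$ is contained in $\Gamma\cup(\Sigma\setminus Z)$. Let $r(\tau)$ be the distance from $(x,\tau)$ to the complement of $\Omega\cup Z$. It is continuous and tends to infinity as $\tau\to0$. Choose $R'>R$ with $\dist((x,\tau),\Gamma)>R'$ for all $\tau\le\tau_1$. If $r(\tau)=R'$ for some $\tau\le\tau_1$, a ball of radius $R'$ touches $\Sigma$ from inside $\Omega$. Since $\Ric=-ng$, the second variation formula gives $H\le n\coth R'$, which is false. Hence $r(\tau_1)>R'$.
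\end{proof}

\section{Integral estimates}\label{integral}

In the rest of the paper, $\Sigma_i=\partial\Omega_i$ are closed connected embedded hypersurfaces with constant mean curvature $H_i=n\coth R_i\to n$. We let $f_i$ be the lower envelope and put
$$\rho_i=\min_{\Sigma_i}\rho=f_i(x_i),\qquad\delta_i=\rho_ie^{R_i}.$$
Lemma \ref{upper} gives $\delta_i\le C$, so $\rho_i\to0$. We pass to subsequences without comment.

\begin{prop}\label{horo}
Let $q_i\in\Sigma_i$ satisfy $\rho(q_i)\le K\rho_i$. In the chart of scale $\rho_i$ at the point of $X$ below $q_i$, the domains $\Omega_i$ converge to a horoball $\{z\ge z_0\}$. The hypersurfaces $\Sigma_i$ converge locally smoothly, with multiplicity one, to its boundary.
\end{prop}
\begin{proof}
In this chart $\Omega_i\subset\{z\ge1\}$. Write $p=(y,z)$.

\emph{Area bound.} The function $\ell=(L^2-|p|^2)/(2Lz)$ satisfies $\nabla^2\ell=\ell b$ and $|\nabla\ell|^2=1+\ell^2$ with respect to $b$. The support of $Y=(\ell-1)_+\nabla\ell$ meets $\{z\ge1\}$ in a compact set, and $\dv_{\Sigma_i}Y\ge\ell(\ell-1)_+$ for large $i$. We have $\ell\ge15/8$ where $|p|\le L/4$. The identity $\int_{\Sigma_i}\dv_{\Sigma_i}Y=H_i\int_{\Omega_i}\dv Y$ therefore gives
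\begin{equation}\label{area}
\limsup_{i\to\infty}|\Sigma_i\cap\{|p|\le L/4\}|\le CL^{n+2}.
\end{equation}

Hence $\Omega_i$ converges in $L^1_{\rm loc}$ to a set $\Omega$. The area measures converge to a Radon measure $\mu$ on pairs $(p,\nu)$, where $\nu=(\nu',\nu_z)$ now denotes the Euclidean unit normal. In the rest of this proof all derivatives are Euclidean and $e=\partial_z$. For compactly supported $Y$, the first variation formula and the divergence theorem become
\begin{gather}
\int\Big(\dv Y-\nu\cdot D_\nu Y-\frac nzY_z-\frac nz\,Y\cdot\nu\Big)d\mu=0,\label{fv}\\
\int z^n\,Y\cdot\nu\,d\mu=\int_\Omega\dv Y\,dy\,dz.\label{dt}
\end{gather}
Apply \eqref{dt} to the divergence-free field $\dv(z^{-n}Y)e-\partial_z(z^{-n}Y)$ and add the result to \eqref{fv}. With $F=1+\nu_z\in[0,2]$ we obtain
\begin{equation}\label{stress}
\int\Big(F\Big(\dv Y-\frac nzY_z\Big)-\nu\cdot D_{\nu+e}Y\Big)d\mu=0.
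\end{equation}
Note that $|\nu'|^2=F(2-F)$. We will show that $F=0$ almost everywhere.

\emph{Monotonicity.} Take $Y=\zeta(|p|)\,(y,0)$ with $\zeta\ge0$ nonincreasing. Then \eqref{stress} reads
$$\int\zeta F(n-2+F)\,d\mu=\int\frac{|\zeta'|}{|p|}\Big(F|y|^2-(\nu'\cdot y)^2-Fz\,\nu'\cdot y\Big)d\mu.$$
The last bracket is at most $F|y|^2+F^2z^2/4\le F|p|^2$. Choosing $\zeta$ to be a function of $|p|/L$, we conclude that
$$\Theta(L)=L^{2-n}\int_{|p|\le L}F\,d\mu$$
is nondecreasing in $L$.

\emph{Decay.} Take $Y=z\zeta(p)e$ in \eqref{stress}, and use \eqref{dt} on the term $z\,\nu'\cdot\nabla_y\zeta$. This gives
$$\int\zeta F(n-2+F)\,d\mu=\int_\Omega z^{1-n}\Delta_y\zeta\,dy\,dz+\int zF\big((2-F)\zeta_z-\nu'\cdot\nabla_y\zeta\big)d\mu.$$
By \eqref{area} we may use
$$\zeta=s^{2-n}(1+s^2/L^2)^{-3},\qquad s^2=|y|^2+(n+4)^2z^2.$$
For this choice $\zeta_z\le0$ and $z|\nabla_y\zeta|\le\zeta/2$. Since $\Delta_ys^{2-n}\le0$, we also have
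$$\Delta_y\zeta\le CL^{-2}|y|^{2-n}(1+|y|^2/L^2)^{-4}.$$
The integral of the right-hand side over $\R^n$ does not depend on $L$. As $\Omega\subset\{z\ge1\}$ and $n\ge3$, it follows that $\int\zeta F\,d\mu\le C$. Letting $L\to\infty$, we get $\int|p|^{2-n}F\,d\mu<\infty$. By dominated convergence $\Theta(L)\to0$ as $L\to\infty$, and so $\Theta\equiv0$.

Thus $\nu=-e$ almost everywhere. By \eqref{dt}, either $\Omega$ is empty and $\mu=0$, or $\Omega=\{z\ge z_0\}$ and $\mu$ is the area measure of its boundary. The usual monotonicity formula for bounded mean curvature shows that $\Sigma_i$ converges to the support of $\mu$ in the local Hausdorff sense. The points $q_i$ stay in a compact set, so $\mu\ne0$. Allard's theorem \cite{Al} and Schauder estimates finish the proof.
\end{proof}

Consequently, for each $K$ and all large $i$, the function $f_i$ is smooth near $\{f_i\le K\rho_i\}$, the domain $\Omega_i$ lies locally above its graph there, and $|\nabla f_i|\to0$ uniformly on that set.

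\section{Intrinsic geometry}\label{intrinsic}

\begin{thm}\label{dich}
Along a subsequence, one of the following holds.
\begin{enumerate}
\item[(i)] $\delta_i$ is bounded away from zero, $\Sigma_i$ is the graph of $f_i$ over $X$, and $f_i\sinh R_i$ converges smoothly to $\varphi>0$ with $\varphi^{-2}h\in\Y$.
\item[(ii)] $\delta_i\to0$ and $f_i(\exp_{x_i}(\delta_iy))/\rho_i\to1+|y|^2$ in $C^\infty_{\rm loc}(\R^n)$.
\end{enumerate}
\end{thm}
\begin{proof}
Fix $s_0$ so small that $|d_g-d_b|\le1/10$ on $\mathcal B_2$ in every chart of scale at most $s_0$. Let $s_i$ be the largest number not exceeding $\min(\delta_i,s_0)$ such that $f_i\le2\rho_i$ on the closed ball $G_i\subset X$ of radius $s_i$ about $x_i$. Proposition \ref{horo} implies $s_i/\rho_i\to\infty$.

Work in the chart of scale $s_i$ at $x_i$, and let $\tau_i=s_i/(8\delta_i)\le1/8$. If $\tau\le\tau_i$, $|y|=1$ and $z\le2\rho_i/s_i$, then
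$$\cosh d_b\big((0,\tau),(y,z)\big)\ge\frac1{2z\tau}\ge2e^{R_i}.$$
Lemma \ref{slide} applies with $G=G_i$. It shows that every point which is not over $G_i$, and is within distance $R_i$ of $(0,\tau_i)$, belongs to $\Omega_i$.

Suppose that $s_i$ is bounded away from zero. Then so is $\delta_i$, and the centers $(0,\tau_i)$ stay in a compact subset of $M$. Their distance to any point with $\rho=K\rho_i$ is at most $R_i-\log K+C$. Hence $f_i\le K\rho_i$ on $X$ for some fixed $K$.

Suppose instead that $s_i\to0$. For $|y|\le L$ and $z=K\rho_i/s_i$,
$$\cosh d_b\big((0,\tau_i),(y,z)\big)\le4(L^2+1)K^{-1}e^{R_i}.$$
By Lemma \ref{chart}, $f_i/\rho_i$ is bounded on each set $\{|y|\le L\}$, uniformly for large $i$.

Let $h_i=h$ in the first case and $h_i=s_i^{-2}h$ in the second. In both cases $u_i=(f_i/\rho_i)^{-(n-2)/2}$ is locally bounded above and away from zero. We have $H_i-n=(2n+o(1))\rho_i^2/\delta_i^2$ and $|\nabla f_i|\to0$. Lemma \ref{graph} thus gives, with respect to $h_i$,
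$$|\Delta u_i|\le o(1)\big(|\nabla^2u_i|+|\nabla u_i|^2\big)+C.$$
The interior $L^p$ estimate and the inequality $\|\nabla u\|_{L^{2p}}^2\le C\|u\|_{L^\infty}\|u\|_{W^{2,p}}$ yield local $W^{2,p}$ bounds. Schauder estimates for the mean curvature equation then yield bounds on all derivatives.

In the first case the graph of $f_i$ is a closed hypersurface contained in $\Sigma_i$, so it equals $\Sigma_i$. Lemma \ref{graph} identifies the limit, and (i) holds.

In the second case $f_i/\rho_i$ converges to a function $\varphi\ge1=\varphi(0)$ on $\R^n$. The metric $\varphi^{-2}|dy|^2$ has scalar curvature $4n(n-1)\sigma^2$, where $\sigma=\lim s_i/\delta_i\in[0,1]$. By Liouville's theorem if $\sigma=0$, and by the classification of Caffarelli, Gidas and Spruck \cite{CGS} if $\sigma>0$, we have $\varphi=1+\sigma^2|y|^2$. If $\sigma<1$, the maximality of $s_i$ forces $\max_{|y|\le1}\varphi=2$, which is false. So $\sigma=1$ and (ii) holds.
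\end{proof}

\section{The defect of geodesic spheres}\label{defect}

In this section and the next we assume alternative (ii) of Theorem \ref{dich}. We use the chart of scale $\delta_i$ at $x_i$ and let $a_i=(0,1)$. By stereographic projection we identify $\R^n\cup\{\infty\}$ with the unit sphere $S^n$. The function
$$\chi=\frac{|y|^2-1}{|y|^2+1}$$
satisfies $\Delta_{S^n}\chi=-n\chi$ and $\chi(\infty)=1$.

\subsection{The limit of the Weyl tensor}
Fix an integer $k\ge2$. We describe tensors by their components in the frame $z\partial_{y_1},\dots,z\partial_{y_n},z\partial_z$. Let $\mathcal P$ be the finite-dimensional space, with any norm, of $4$-tensors whose components are linear combinations of
$$y^\alpha z^j(\log z)^l,\qquad j\ge2,\quad|\alpha|+j\le k.$$
Here $l$ is bounded in terms of $k$, and $l=0$ if $j<n$. We call $|\alpha|+j$ the \emph{degree}. The expansion in Definition \ref{def} and Taylor's theorem at $x_i$ give $Q_i\in\mathcal P$ with
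\begin{equation}\label{taylor}
W=Q_i+O(\delta_i^{k+1/2}z^2)
\end{equation}
on each box, together with covariant derivatives. Put
$$\omega_i=\|Q_i\|+\delta_i^{k+1/4},\qquad Q=\lim Q_i/\omega_i\in\mathcal P.$$
Then $\omega_i\to0$ and $W/\omega_i\to Q$. Since $g$ is Einstein, $Q$ is a \emph{Weyl field} on $(\HH^{n+1},b)$. By this we mean that it has the algebraic symmetries of a Weyl tensor and satisfies the second Bianchi identity.

For a unit speed geodesic $\gamma$ we write $Q_\gamma=Q(\cdot,\dot\gamma,\cdot,\dot\gamma)$, in a parallel frame along $\gamma$. We denote by $w$ the coefficient of $z^2$ in the components of $Q$ tangent to $\R^n$. The Weyl tensor of $\rho^2g$ restricts on $TX$ to that of $h$ \cite{FG}. Hence $w$ is the limit of the Weyl tensors of $\delta_i^{-2}h$, divided by $\omega_i$.

\begin{lemm}\label{bianchi}
A Weyl field $Q\in\mathcal P$ vanishes in each of the following cases:
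\begin{enumerate}
\item[(i)] $Q$ has degree less than $n$ and $w=0$;
\item[(ii)] $Q_\gamma=0$ for every geodesic $\gamma$ issuing from the boundary point $0$.
\end{enumerate}
\end{lemm}
\begin{proof}
Write $b=dt^2+e^{2t}|dx|^2$, $e_0=\partial_t$ and $e_a=e^{-t}\partial_{x_a}$. Then $\nabla_{e_a}e_0=e_a$ and $\nabla_{e_a}e_b=-\delta_{ab}e_0$. Split $Q$ into $Q^{(2)}=(Q_{0a0b})$, $Q^{(1)}=(Q_{0abc})$ and $Q^{(0)}=(Q_{abcd})$. The Bianchi identity and its trace give
\begin{align*}
(\partial_t+n)Q^{(2)}&=\mathcal LQ^{(1)},&(\partial_t+3)Q^{(1)}&=\mathcal LQ^{(2)},\\
(\partial_t+n)Q^{(1)}&=\mathcal LQ^{(0)},&(\partial_t+2)Q^{(0)}&=\mathcal LQ^{(1)}+\mathcal L_0Q^{(2)}.
\end{align*}
Each $\mathcal L$ stands for a constant linear combination of derivatives along the $e_a$, and $\mathcal L_0$ is a constant linear map.

For (i) take $t=-\log z$, so that $\mathcal L$ raises the power of $z$. Let $z^j$ be the lowest power in $Q$. Since $j<n$, the two equations on the left show that it occurs only in $Q^{(0)}$. The last equation then gives $j=2$, contrary to $w=0$.

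For (ii) use the horospheres centered at $0$, so that $Q^{(2)}=0$. Along each geodesic from $0$, the field $Q$ is bounded as $t\to-\infty$. The two equations on the right give first $Q^{(1)}=0$ and then $Q^{(0)}=0$.
\end{proof}

\subsection{The limit of the defect}
Where $d=d_{a_i}$ is smooth, define
$$D_i=\sinh^2d\,(n\coth d-\Delta d).$$
Let $\gamma$ be the geodesic from $a_i$ to a point of $\mathcal B_L$. On $\dot\gamma^\perp$ write $\nabla^2d=\coth t\,g+B$. The Riccati equation and the fact that $W$ is trace free give
\begin{equation}\label{riccati}
(\sinh^2t\,B)'=-\sinh^2t\,(W_\gamma+B^2),\qquad D_i'=\sinh^2t\,|B|^2.
\end{equation}
By \eqref{taylor} and Lemma \ref{chart}, $|W|\le C\omega_iz^2\le C\omega_ie^{-2t}$ along $\gamma$, with $C=C(L)$. Hence $|B|\le C\omega_ite^{-2t}$. Regard $D_i$ as a function of $y$ on the graph of $f_i$. Dominated convergence shows that, locally uniformly,
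\begin{equation}\label{DQ}
\frac{D_i}{\omega_i^2}\to D_Q(y):=\int_0^\infty\sinh^{-2}t\,\Big|\int_0^t\sinh^2s\;Q_{\gamma}(s)\,ds\Big|^2dt,
\end{equation}
where $\gamma$ is now the hyperbolic ray from $(0,1)$ to $(y,0)$.

\subsection{The first moment}
Let $\mathcal V_d$ be the space of symmetric matrices $T$ of polynomials on $\R^n$, of degree at most $d$ and vanishing to second order at $0$, with $\tr T=0$ and $T_{ab}y_b=0$. Set $\dot T=y\cdot\partial T$, $c_n=\frac{n-2}{4(n-1)}$ and $U=\big(\frac2{1+|y|^2}\big)^{(n-2)/2}$. For $2d<n-2$ let $U_1=O(|y|^{d+2-n})$ solve
\begin{equation}\label{corr}
\Delta U_1+\frac{n(n+2)}{(1+|y|^2)^2}\,U_1=c_n\,U\,\partial_a\partial_bT_{ab},
\end{equation}
and define
$$I(T)=\int_{\R^n}\Big(\tfrac14\partial_c\dot T_{ab}\,\partial_cT_{ab}-\tfrac12\partial_a\dot T_{ab}\,\partial_cT_{cb}\Big)U^2-UU_1\,\partial_a\partial_b\dot T_{ab}\;dy.$$
Two choices of $U_1$ differ by $U$ times a first spherical harmonic of $S^n$. This does not affect $I$, because on each sphere $\{|y|=r\}$ the function $\partial_a\partial_b\dot T_{ab}$ is orthogonal to affine functions. Up to a positive factor, $I$ is the quadratic form arising from the Pohozaev identity in \cite{KMS}, restricted to degrees below $(n-2)/2$.

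\begin{thm}[{\cite[Appendix]{KMS}}]\label{kms}
If $n\le24$ and $2d<n-2$, then $I$ is positive definite on $\mathcal V_d$.
\end{thm}

The form $I$ is positive definite on $\mathcal V_2$ for every $n\ge7$. Indeed, there $T_{ab}=A_{acbd}y_cy_d$ for an algebraic Weyl tensor $A$, so $\partial_aT_{ab}=0$ and $I(T)=\frac12\int|\partial T|^2U^2$.

The following lemma is proved in the Appendix.

\begin{lemm}\label{low}
If $Q\neq0$ has degree $d<(n-2)/2$, there is a nonzero $T\in\mathcal V_d$ with
$$(n-1)(n-2)\int_{S^n}D_Q\,\chi=I(T).$$
\end{lemm}

\begin{prop}\label{moment}
Assume \eqref{A} and $Q\ne0$. Then either $D_Q$ is not integrable on $S^n$, or $\int_{S^n}D_Q\,\chi>0$.
\end{prop}
\begin{proof}
Let $d$ be the degree of $Q$. Suppose first that $2d<n-2$. By Lemma \ref{bianchi}(i), $w\ne0$, so the Weyl tensor of $h$ is not identically zero. If it vanishes nowhere, then $\omega_i$ is comparable to $\delta_i^2$, and so $d=2$. Otherwise $n\le24$. In both cases Lemma \ref{low} gives a positive moment.

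Now suppose that $2d\ge n-2$. Let $l$ be the highest power of $\log z$ among the terms of degree $d$. As $\lambda\to\infty$, the fields $Q(\lambda p)/(\lambda^d\log^l\lambda)$ converge to a nonzero homogeneous Weyl field $\tilde Q\in\mathcal P$. They are uniformly $O(z^2)$ on each box. For a unit vector $\theta\in\R^n$, dilation by $1/\lambda$ takes the ray from $(0,1)$ to $(\lambda\theta,0)$ to a ray that converges to the geodesic $\gamma$ from $0$ to $(\theta,0)$. After shifting $t$ by $\log\lambda$ in \eqref{DQ}, Fatou's lemma gives
$$\liminf_{\lambda\to\infty}\frac{D_Q(\lambda\theta)}{\lambda^{2d+2}}\ge\frac14\int_{-\infty}^\infty e^{-2t}\Big|\int_{-\infty}^te^{2s}\tilde Q_\gamma(s)\,ds\Big|^2dt.$$
By Lemma \ref{bianchi}(ii), the right-hand side is positive for an open nonempty set of $\theta$. For large $\lambda$ the measure of $S^n$ is comparable to $\lambda^{-n-1}d\lambda\,d\theta$. Since $2d+2\ge n$, the integral of $D_Q$ diverges.
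\end{proof}

\section{Strong approximation to geodesic spheres}\label{strong}

\begin{thm}\label{close}
Assume \eqref{A} and alternative {\rm(ii)} of Theorem \ref{dich}. Then every limit point of $x_i$ is flat, and for every $k$
$$R_i\ge\dist(a_i,\Sigma_i)\ge R_i-O(\delta_i^k).$$
\end{thm}
\begin{proof}
Fix $k\geq2$, let $\omega_i$ and $Q$ be as in Section \ref{defect}, and consider on $\Sigma_i$ the function
$$\psi_i=d_{a_i}-R_i.$$
We use $y$ as a coordinate on the graph of $f_i$, which in our chart is $z=e^{-R_i}(1+|y|^2+o(1))$. The metrics $\hat g_i=\sinh^{-2}R_i\;g|_{\Sigma_i}$ converge locally smoothly to the round metric. By \eqref{dist} and Lemma \ref{chart}, $\psi_i\to0$ and $\langle\nabla d_{a_i},\nu\rangle\to1$ locally uniformly. The vertical segment from $a_i$ to the point of the graph over $y=0$ has length $R_i$ and meets $\Sigma_i$ orthogonally. Hence
\begin{equation}\label{norm}
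\psi_i(0)=0,\qquad d\psi_i(0)=0.
\end{equation}

\emph{The equation.} For $d=d_{a_i}$ we have
$$\Delta_{\Sigma_i}d=\Delta d-\nabla^2d(\nu,\nu)-H_i\langle\nabla d,\nu\rangle.$$
Since $\nabla^2d$ is bounded and annihilates $\nabla d$, both $\nabla^2d(\nu,\nu)$ and $1-\langle\nabla d,\nu\rangle$ are $O(|d\psi_i|_g^2)$. Multiplying by $\sinh^2R_i$, we find on compact sets
\begin{equation}\label{eqn}
\Delta_{\hat g_i}\psi_i+(n+o(1))\psi_i=-(1+o(1))D_i+O(|d\psi_i|_{\hat g_i}^2).
\end{equation}
The $L^p$ argument in the proof of Theorem \ref{dich} shows that $\psi_i\to0$ in $C^1_{\rm loc}$. We may therefore regard \eqref{eqn} as a linear equation whose first order coefficients tend to zero.

\emph{A global lower bound.} Put
$$N_i=\omega_i^2+\sup_{|y|\le2}|\psi_i|\to0.$$
We claim that
\begin{equation}\label{lower}
\psi_i\ge-3N_i\quad\text{on all of }\Sigma_i.
\end{equation}
Let $Z$ and $\Gamma$ be as in Lemma \ref{slide}, with $G=\{|y|\le2\}$. By \eqref{dist} and Lemma \ref{chart}, $d_{a_i}$ increases as one moves down a vertical line in $\Gamma$. So $d_{a_i}\ge R_i-N_i$ on $\Gamma$. By the same two results, for $q\in\Gamma$ and $\tau\ge0$,
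$$\frac{\partial}{\partial\tau}\,d\big((0,e^{-\tau}),q\big)=\frac{4-e^{-2\tau}}{4+e^{-2\tau}}+o(1)\ge\frac12.$$
Thus $\dist((0,e^{-\tau}),\Gamma)>R_i$ for all $\tau\ge3N_i$. By Lemma \ref{slide}, the ball of radius $R_i$ about $(0,e^{-3N_i})$ does not meet $\Sigma_i\setminus Z$. Its center is at distance $3N_i$ from $a_i$, which proves \eqref{lower} on $\Sigma_i\setminus Z$. On $\Sigma_i\cap Z$ it holds by the definition of $N_i$.

\emph{The limit.} The nonnegative functions $\psi_i/N_i+3$ equal $3$ at the origin. By \eqref{eqn} and \eqref{DQ}, they solve linear equations with locally bounded coefficients and right-hand sides. The Harnack inequality and $L^p$ estimates show that $\psi_i/N_i\to\Psi$ in $C^1_{\rm loc}(\R^n)$. With $\beta=\lim\omega_i^2/N_i$ we have
\begin{equation}\label{one}
\beta+\sup_{|y|\le2}|\Psi|=1
\end{equation}
and
$$\Psi\ge-3,\qquad-\Delta_{S^n}\Psi=n\Psi+\beta D_Q\ge-3n\quad\text{on }S^n\setminus\{\infty\}.$$
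Near $\infty$, the function $\Psi$ differs by a smooth function from a superharmonic function that is bounded below. Such a function extends superharmonically across a point. It follows that $\Psi$ and $\beta D_Q$ are integrable, and that
$$-\Delta_{S^n}\Psi-n\Psi=\beta D_Q+\alpha\,\boldsymbol\delta_\infty$$
as distributions on $S^n$, where $\boldsymbol\delta_\infty$ is the unit point mass and $\alpha\ge0$. Testing against $\chi$ gives
$$\int_{S^n}\beta D_Q\,\chi+\alpha=0.$$
Proposition \ref{moment} forces $\beta Q=0$, and then $\alpha=0$. So $\Psi$ is a first spherical harmonic, and it vanishes by \eqref{norm}. From \eqref{one} we conclude that $\beta=1$ and $Q=0$.

This means that $\|Q_i\|=o(\delta_i^{k+1/4})$ and $N_i=O(\delta_i^{2k})$. The argument applies to every subsequence, so these estimates hold for the whole sequence. The second one and \eqref{lower} give the bound on the distance.

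Finally, each coefficient of degree at most $k$ in the unscaled expansion of $W$ at $x_i$ is bounded by $C\delta_i^{-k}|\log\delta_i|^C\|Q_i\|$, which tends to zero. These coefficients therefore vanish at any limit point of $x_i$. Since $k$ is arbitrary, that point is flat.
\end{proof}

\section{Existence and uniqueness of constant mean curvature foliations}\label{final}

\subsection{Convergence}
Theorem \ref{main1}(a) follows from Theorems \ref{dich} and \ref{close}. For part (b) we have to deal with flat points.

Call the sequence $\Sigma_i$ \emph{calibrated} if $\Omega_i$ exhausts $M$ and $\nu$ extends to a unit vector field with $|\dv\nu|\le n+1$ on the $1$-neighborhood of $\Sigma_i$. A far leaf of a constant mean curvature foliation is touched from inside by a level set of $\rho$, so $n<H\le n+o(1)$ by Lemmas \ref{graph} and \ref{upper}. Divergent sequences of leaves therefore have $H_i\to n$ and are calibrated. Theorem \ref{main1}(b) is now a consequence of the following statement.

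\begin{prop}\label{cal}
Assume \eqref{A}. If a calibrated sequence satisfies alternative {\rm(ii)} of Theorem \ref{dich}, then $M$ is hyperbolic space.
\end{prop}
\begin{proof}
We make Kasue's inradius rigidity \cite{Ka} quantitative, using an excess function as in \cite{AG}. Let $\eta_i=R_i-\dist(a_i,\Sigma_i)$, which is $O(\delta_i^k)$ for every $k$ by Theorem \ref{close}. The ball $B_{R_i-\eta_i}(a_i)$ lies in $\Omega_i$. On it, set
$$\mathcal E_i=d_{a_i}+\dist(\cdot,\Sigma_i)-(R_i-\eta_i)\ge0.$$
This function is $2$-Lipschitz and vanishes on a shortest geodesic from $a_i$ to $\Sigma_i$. Laplacian comparison gives, in the weak sense,
\begin{equation}\label{comp}
\begin{aligned}
\Delta d_{a_i}&\le n\coth d_{a_i},\\
\Delta\dist(\cdot,\Sigma_i)&\le-n\coth\big(R_i-\dist(\cdot,\Sigma_i)\big)\le-n\coth(d_{a_i}+\eta_i).
\end{aligned}
\end{equation}
Hence $\Delta\mathcal E_i\le C\eta_i$ where $d_{a_i}\ge1$.

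Fix $\sigma\in(0,1)$ and a point $q$ with $2\le d_{a_i}(q)\le R_i-\sigma$. Join a zero of $\mathcal E_i$ on $\{d_{a_i}=2\}$ to $q$, first along this sphere and then radially. Since $M$ has bounded geometry, the weak Harnack inequality on a chain of balls along this path gives
$$\int_{B_{\sigma/10}(q)}\mathcal E_i\le\eta_i\exp\big(C_\sigma d_{a_i}(q)\big).$$
As $\mathcal E_i$ is Lipschitz and $\sigma$ is arbitrary,
\begin{equation}\label{excess}
\mathcal E_i\to0\quad\text{uniformly where }2\le d_{a_i}\le\min\big(R_i-\eta_i,\,2|\log\delta_i|\big).
\end{equation}

Suppose that $R_i-|\log\delta_i|\to\infty$. On compact sets $d_{a_i}=|\log\delta_i|+O(1)$, so \eqref{excess} applies on them. Let $\mathfrak b=\lim(d_{a_i}-|\log\delta_i|)$. After subtracting constants, $\dist(\cdot,\Sigma_i)\to-\mathfrak b$. By \eqref{comp}, $\Delta\mathfrak b=n$. Thus $\mathfrak b$ is smooth and $|\nabla\mathfrak b|=1$. Bochner's formula gives $\nabla^2\mathfrak b=g-d\mathfrak b^2$, so $g=d\mathfrak b^2+e^{2\mathfrak b}g'$ on a product $\R\times M'$. The metric $g'$ is flat because the curvature of $g$ is bounded, and $M'=\R^n$ because the injectivity radius of $g$ is positive. So $M=\HH^{n+1}$.

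It remains to exclude $R_i\le|\log\delta_i|+C$. In that case \eqref{excess} shows that every point with $d_{a_i}=R_i+o(1)$ is within $o(1)$ of $\Sigma_i$.

By the divergence theorem, a calibrated $\Omega_i$ minimizes perimeter in unit balls about points of $\Sigma_i$, up to $n+1$ times the volume of the symmetric difference. Such almost minimizers are compact, and their boundaries converge in the local Hausdorff sense \cite{Mag}. A Euclidean perimeter minimizer that contains a half-space and touches its boundary is that half-space. So the regularity theorem for almost minimizers gives $r_0\in(0,1)$ with the following property. If an almost minimizer in $\HH^{n+1}$ contains a unit ball touching its boundary at $q$, then it is the region below a $C^1$ graph in a coordinate cylinder containing $B_{r_0}(q)$.

Since $\Omega_i$ exhausts $M$, the hypersurface $\Sigma_i$ has points with $\rho\to0$ over a fixed point of $X$ other than $\lim x_i$. At these points $d_{a_i}\ge|\log\delta_i|+|\log\rho|-C>R_i+1$. By connectedness there is $p_i\in\Sigma_i$ with $d_{a_i}(p_i)=R_i+r_0/2$. Let $q_i$ be the point at distance $R_i$ from $a_i$ on a shortest geodesic to $p_i$.

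Pass to a limit based at $q_i$. We get points $p,q\in\HH^{n+1}$, an almost minimizer $\Omega$, and a function $\mathfrak b=\lim(d_{a_i}-R_i)$ with
$$\{\mathfrak b<0\}\subset\Omega,\qquad\{\mathfrak b=0\}\subset\partial\Omega,\qquad p\in\partial\Omega,\qquad\mathfrak b(p)=r_0/2.$$
The set $\{\mathfrak b<0\}$ contains a unit ball touching $\partial\Omega$ at $q$. In the cylinder at $q$, the interior of $\Omega$ is connected, meets $\{\mathfrak b<0\}$ and misses $\{\mathfrak b=0\}$. Hence $\mathfrak b\le0$ on its closure, which contains $p$. This is a contradiction.
\end{proof}

\subsection{Existence}
The following result is due to Mazzeo and Pacard \cite{MP}. We recall the proof in order to record the local uniqueness that it gives.

\begin{prop}\label{exist}
Let $\hat h=\varphi^{-2}h\in\Y$ be nondegenerate. There is a neighborhood of $\varphi$ in $C^{2,\alpha}(X)$ which, for each small $\varepsilon>0$, contains exactly one function $\varphi_\varepsilon$ such that $\{\rho=\varepsilon\varphi_\varepsilon\}$ has mean curvature $n\sqrt{1+\varepsilon^2}$. These hypersurfaces foliate a neighborhood of infinity, and $\varphi_\varepsilon\to\varphi$ as $\varepsilon\to0$.
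\end{prop}
\begin{proof}
Let $\mathcal G(\varepsilon,\phi)=\varepsilon^{-2}\big(H(\{\rho=\varepsilon\phi\})-n\sqrt{1+\varepsilon^2}\big)$. By the computation in Lemma \ref{graph}, as $\varepsilon\to0$,
$$\mathcal G(\varepsilon,\phi)\to\frac{\Scal(\phi^{-2}h)-n(n-1)}{2(n-1)},\qquad\varepsilon\,\partial_\varepsilon\mathcal G\to0.$$
The first limit holds in $C^1$, as maps from a neighborhood of $\varphi$ to $C^{0,\alpha}(X)$. Its derivative at $\varphi$ in the direction $\varphi v$ is $\Delta_{\hat h}v+nv$. The implicit function theorem gives $\varphi_\varepsilon$ and shows that $\varepsilon\,\partial_\varepsilon\varphi_\varepsilon\to0$. Hence $\partial_\varepsilon(\varepsilon\varphi_\varepsilon)>0$ for small $\varepsilon$.
\end{proof}

\subsection{Uniqueness}
\begin{proof}[{\bf Proof of Theorem \ref{main2}}]
The round metric is degenerate, so $M$ is not hyperbolic space.

Suppose that $\Y$ contains infinitely many metrics $\phi_i^{-2}h$. From the foliation of the $i$-th one, choose a leaf so far out that the resulting sequence is calibrated, has $H_i\to n$, and has rescaled graph functions within $1/i$ of $\phi_i$ in $C^{2,\alpha}$. By Theorem \ref{dich} and Proposition \ref{cal}, the $\phi_i$ accumulate at the conformal factor of a metric in $\Y$. This is impossible, because nondegenerate metrics are isolated in $\Y$. So $\Y$ is finite.

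Apply Theorem \ref{main1} and Proposition \ref{exist}, with $\varepsilon=1/\sinh R_i$. They show that every sufficiently far leaf of a constant mean curvature foliation is a leaf of one of the finitely many Mazzeo--Pacard foliations. The rescaled graph functions of these families lie in disjoint neighborhoods. By continuity in $t$, all far leaves belong to the same family, and this proves (i).

If there is no flat point, the same two results apply to any sequence with $H_i\to n$. Together with Lemma \ref{upper}, this proves (ii).
\end{proof}

\appendix
\section{Proof of Lemma \ref{low}}

Here $d\ge2$ and $2d<n-2$, so $n\ge7$ and $Q$ is a polynomial. By Lemma \ref{bianchi}(i), $w\ne0$.

\emph{The tensor $T$.} Choose conformal normal coordinates at $x_i$ to order $k$ \cite{LP}, with conformal factor equal to $1$ at $x_i$, and rescale them by $\delta_i$. The conformally changed metric becomes $\exp(T_i+O(\delta_i^{k+1}))$, with $T_i\in\mathcal V_k$ and $T_i\to0$. Its Weyl tensor is
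$$W'(T_i)+O(\|T_i\|^2+\delta_i^{k+1}),$$
where $W'$ is the linearized Weyl operator of $\R^n$. The rescaled change of coordinates tends to the identity and the conformal factor tends to $1$. So this tensor, divided by $\omega_i$, still converges to $w$.

The operator $W'$ is injective on $\mathcal V_k$ when $n\ge4$ \cite{Br1}. Hence $T_i/\omega_i$ converges to some $T$ with $W'(T)=w$. As $W'$ lowers degrees by two, $T$ is a nonzero element of $\mathcal V_d$.

\emph{A model family.} Let $h^\lambda=\exp(\lambda T)$. Let $g^\lambda=z^{-2}(dz^2+h_z^\lambda)$ be its formal Poincar\'e--Einstein expansion \cite{FG}, truncated to powers of $z$ below $n$. On any box it is a metric for small $\lambda$, and $|\Ric+ng^\lambda|=O(z^{n-1})$.

The construction commutes with dilations. Therefore the coefficients of $\lambda^j$ in $h^\lambda_z$, and in the components of $\Ric+ng^\lambda$, are polynomials in $(y,z)$ of degree at most $jd$. Since $2d<n-1$, it follows that
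$$|\Ric+ng^\lambda|=O(|\lambda|^3z^{n-1}).$$
In particular, the $\lambda$-derivative at $0$ of the Weyl tensor of $g^\lambda$ is a Weyl field of degree at most $d$, with boundary coefficient $w$. It equals $Q$ by Lemma \ref{bianchi}(i).

Let $d^\lambda(p,q)$ be the length of the $g^\lambda$-geodesic from $p$ to $q$ that is close to the hyperbolic one. After the change of parameter $d\tau=z\,dt$, the geodesic flow extends smoothly and transversally to $\{z=0\}$ \cite{GGSU}. By the implicit function theorem,
\begin{equation}\label{renorm}
d^\lambda(p,q)+\log z(p)+\log z(q)
\end{equation}
is smooth in $p$, $q$ and $\lambda T$, up to $\{z=0\}$, for $p\ne q$. Define $v_\lambda$ by
$$v_\lambda(y)^{-2/(n-2)}=\lim_{z\to0}z\sinh d^\lambda\big((0,1),(y,z)\big),$$
and expand $v_\lambda=U+\lambda U_1+\lambda^2U_2+O(\lambda^3)$.

To estimate the coefficients at $|y|=L\ge1$, dilate by $1/L$. This replaces $(0,1)$ by $(0,1/L)$, and $\lambda T$ by $\lambda L^d$ times a uniformly bounded element of $\mathcal V_d$. The smoothness of \eqref{renorm} gives
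\begin{equation}\label{growth}
|\partial^l(U_j/U)|\le C_l(1+|y|)^{jd-l},\qquad j=1,2.
\end{equation}

The geodesic sphere of radius $t$ about $(0,1)$ is locally a graph $z=f_t(y)$, and $f_t\sinh t\to v_\lambda^{-2/(n-2)}$ smoothly as $t\to\infty$. Its mean curvature can be computed from Lemma \ref{graph}. It can also be computed from \eqref{riccati}, where the Ricci error only contributes $O(\lambda^3)$ to the defect. Comparing the two results gives
\begin{equation}\label{scal}
\Scal\big(v_\lambda^{4/(n-2)}h^\lambda\big)=n(n-1)-2(n-1)\lambda^2D_Q+O(\lambda^3).
\end{equation}
The term of order $\lambda$ in this identity is equation \eqref{corr}.

\emph{The Pohozaev identity.} Since $\det h^\lambda=1$, the Yamabe Lagrangian density is
$$\mathfrak L=|dv_\lambda|^2_{h^\lambda}+c_n\Scal(h^\lambda)\,v_\lambda^2-\tfrac{(n-2)^2}4\,v_\lambda^{2n/(n-2)}.$$
Replace $v_\lambda(y)$ by $\varepsilon^{(n-2)/2}v_\lambda(\varepsilon y)$ and $T(y)$ by $T(\varepsilon y)$. Then $\mathfrak L(y)$ becomes $\varepsilon^n\mathfrak L(\varepsilon y)$, whose derivative at $\varepsilon=1$ is a divergence. We integrate the coefficient of $\lambda^2$ in this derivative over $\{|y|\le L\}$ and let $L\to\infty$. By \eqref{growth}, all boundary terms are $O(L^{2d+2-n})$ and disappear. Hence the contributions from varying $v_\lambda$ and from varying $T$ add up to zero.

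The variation of $U$ is $-\frac{n-2}2\chi U$, and $U^{2n/(n-2)}dy$ is the measure of $S^n$. By \eqref{scal}, the first contribution is
$$2c_n(n-1)(n-2)\int_{S^n}D_Q\,\chi.$$

For the second contribution, note that $T_{ab}\partial_bU=0$. The gradient term therefore plays no role at order $\lambda^2$. Moreover,
\begin{multline*}
\Scal(h^\lambda)=\lambda\,\partial_a\partial_bT_{ab}\\
+\lambda^2\Big(\tfrac12\partial_aT_{ab}\,\partial_cT_{cb}-\tfrac14\partial_cT_{ab}\,\partial_cT_{ab}-\partial_a(T_{ab}\,\partial_cT_{cb})\Big)+O(\lambda^3).
\end{multline*}
The divergence term integrates to zero against the radial function $U^2$, because $T_{ab}y_a=0$. So the second contribution is $-2c_nI(T)$, and the lemma follows. \qed

\end{document}
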